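\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hg}{\mathcal{H}_{2g+1}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title{Zeros of high order and large ranks in quadratic twist families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an odd prime power $q$ and a point on the critical line. We show that the proportion of quadratic Dirichlet $L$--functions of genus $g$ over $\F_q[x]$ which vanish there to order at least $R$ is $\ll \exp(-cR^2)$ for $R\le g^{1/4}$, and is $\ll R^{-BR}$ for every fixed $B$ when $R\le c_Bg/\log g$. The explicit formula gives such a bound only for one value of $B$, and this is what limits the known results on negative moments. The proof applies to the quadratic twists of any $2$-adic Galois representation, over $\F_q(x)$ and, under GRH, over $\Q$. For every abelian variety, it gives Smith's bound on the $m^{\text{th}}$ exponential moment of the rank for $m\le c\log\log X$, in place of $m\le c\log\log\log X$. Over function fields this range is optimal.
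\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime power $q$, and let $\Hg$ be the set of monic, square-free polynomials of degree $2g+1$ in $\F_q[x]$. For $k,\beta>0$, consider the negative moment
\begin{equation}\label{negmom}
\frac{1}{|\Hg|}\sum_{D\in\Hg}\frac{1}{|L(1/2+\beta+it,\chi_D)|^{k}}.
\end{equation}
For the Riemann zeta-function, Gonek \cite{gonek} conjectured the size of the corresponding moments for all $k$ and all shifts; see \cite{bfh} for recent progress. Bui, Florea and Keating \cite{bfk} gave nearly sharp bounds for \eqref{negmom} when $\beta\gg g^{-1/(2k)+\epsilon}$. Florea \cite{florea} reached $\beta\gg g^{-1/k+\epsilon}$ for $k\ge1$, and raised the problem of treating all $k$ with shifts close to $1/g$. Homological stability handles integer $k$ when $q$ is large, but at a fixed distance from the critical line \cite{wang}.

These ranges shrink with $k$ because of $L$--functions with many zeros near the point under consideration. The model is $(1-q^{N(1/2-s)})^R$ with $NR=2g$. Its reciprocal at $s=1/2+\beta$ has size
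\begin{equation}\label{model}
\Big(1+\frac{R}{g\beta}\Big)^{R},
\end{equation}
up to a factor $e^{O(R)}$. To control the $k^{\text{th}}$ moment at $\beta=1/g$, one must therefore show that a cluster of $R$ zeros has probability at most about $R^{-kR}$. This is needed for $R$ as large as $g/\log g$, which is the largest order that the Riemann hypothesis permits. The explicit formula, combined with high moments of sums over primes, gives $R^{-BR}$ with a constant $B$ determined by the length of the Dirichlet polynomials that one can average. The same limitation appears for ranks of elliptic curves, where Heath-Brown \cite{hb} obtained the bound $(3R/2)^{-R/12}$ under GRH (see also \cite{mw}).

In this paper we remove the limitation for zeros lying exactly at the given point. Write $r_t(D)$ for the order of vanishing of $L(s,\chi_D)$ at $s=1/2+it$, and put
$$\Phi(R,\ell)=\min\Big\{R^2,\ \big(R^2\ell\log^2\ell\big)^{1/3}\Big\}.$$

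\begin{thm}\label{thm_zeros}
Fix $t\in\mathbb{R}$. There is $c=c(q,t)>0$ such that, uniformly for $g\ge2$ and $R\ge1$,
$$\frac{\#\{D\in\Hg : r_t(D)\ge R\}}{|\Hg|}\ll_{q,t}\exp\big(-c\,\Phi(R,g)\big).$$
In particular, the left side is $\ll\exp(-cR^2)$ for $R\le g^{1/4}$. For every $B>0$ there is $c_B>0$ such that it is $\ll_B R^{-BR}$ for $R\le c_Bg/\log g$.
\end{thm}

At the central point, the case $R=1$ is the density one form of Chowla's conjecture. It was recently proved by Koymans, Pagano and Shusterman \cite{kps} for $q\equiv1 \bmod 8$, and by Shen \cite{shen} for all odd $q$, with the bound $O(g^{-1/2000})$. Combining this with Theorem \ref{thm_zeros}, we find that outside a set of power-saving size, the factor \eqref{model} attached to the central zero has no effect on any moment.

\begin{cor}\label{cor_moments}
For every $k>0$ there are $\delta>0$ and sets $\mathcal{E}\subset\Hg$ with $|\mathcal{E}|\ll q^{(2-\delta)g}$ such that, uniformly for $\beta\ge1/g$,
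$$\frac{1}{|\Hg|}\sum_{D\in\Hg\setminus\mathcal{E}}\Big(1+\frac{r_0(D)}{g\beta}\Big)^{k\,r_0(D)}=1+O\big(g^{-1/4000}\big).$$
\end{cor}

We stress that our method is algebraic. It does not see zeros which are close to the point without being equal to it, and so it does not extend the range of $\beta$ in \eqref{negmom} itself.

On the other hand, it applies far beyond the hyperelliptic ensemble. Let $K$ be $\F_q(x)$ or $\Q$. Let $\mathcal{D}(X)$ be the set of square-free monic polynomials, or square-free positive integers, of norm at most $X$, and let $\chi_d$ denote the Galois character of $K(\sqrt d)/K$. Fix a finite set $\Sigma$ of places containing $\infty$, and containing $2$ if $K=\Q$. Let $\Sigma(d)$ be the union of $\Sigma$ and the primes dividing $d$, and let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$. By GRH we mean the Riemann hypothesis for Dedekind zeta-functions.

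\begin{thm}\label{thm_main}
Let $V$ be a continuous, finite-dimensional representation of $G_\Sigma$ over $\Q_2$, and put
$$h(d)=\dim H^1(G_{\Sigma(d)},V\otimes\chi_d).$$
If $K=\Q$, assume GRH. There is $c>0$ such that, uniformly for $X\ge16$ and $R\ge1$,
$$\#\{d\in\mathcal{D}(X): h(d)\ge R\}\ll X\exp\big(-c\,\Phi(R,\log X)\big).$$
The constants depend only on $K$, $\Sigma$ and $V$.
\end{thm}

\begin{cor}\label{cor_ranks}
Let $A$ be an abelian variety over $K$, with quadratic twists $A^d$. If $K=\Q$, assume GRH. Then the bound of Theorem \ref{thm_main} holds with $\rank A^d(K)$ in place of $h(d)$. Moreover, there are $c,C>0$ such that
\begin{equation}\label{expmom}
\sum_{d\in\mathcal{D}(X)}\exp\big(m\rank A^d(K)\big)\ll X\exp(Cm^2)\qquad\text{for }0<m\le c\log\log X.
\end{equation}
\end{cor}

Smith \cite[Theorem 1.1]{smith2} proved \eqref{expmom} unconditionally, over any number field, for $m<c\log\log\log X$. This gives a Gaussian tail for ranks up to a multiple of $\log\log\log X$, while Corollary \ref{cor_ranks} gives one up to $(\log X)^{1/4}$. Tate and Shafarevich \cite{ts} found quadratic twists of a constant supersingular elliptic curve over $\F_p(x)$ with rank $\gg\log X/\log\log X$, for a sequence of $X$. One such twist violates \eqref{expmom} when $m$ is a large multiple of $\log\log X$. Thus over function fields the range in \eqref{expmom} is optimal up to the value of $c$, and the exponent $\Phi$ has the right order when $R\asymp\log X/\log\log X$. We do not expect $\Phi$ to be sharp for smaller $R$.

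Section \ref{background} collects the facts that we quote. Section \ref{setup} contains the main lemmas, and Theorem \ref{thm_main} is proved in section \ref{proof_main}. The remaining results are deduced in section \ref{applications}.

The proof borrows three ideas. The passage from zeros to $2$-adic cocycles is the starting point of \cite{kps,shen}, and a version modulo a prime appears in \cite{els}. Lemma \ref{reciprocity} is a form of Smith's construction of governing fields for the Cassels--Tate pairing \cite{smith1}, which descends from R\'edei reciprocity \cite{stevenhagen}. Letting the lattice in $V$ depend on $d$, as in Lemma \ref{full}, is analogous to the use of favored twists in \cite{smith2}.

The difference from \cite{smith2} is that we never estimate the distribution of the $2$-Selmer group, which is hard to control when $d$ has many small prime factors. We write $d=d_0d_1$, where $d_1$ is the product of a few of the largest primes, and we fix $d_0$. The candidates for $2$-adic classes then lie in a space $W$ which may be very large. We show that reciprocity imposes about $j\dim W$ conditions on $d_1$ for a given $j$-tuple of candidates to lift, and this cancels the $|W|^j$ choices of the tuple, whatever $W$ may be. The field governing all of these conditions is enormous, but each linear combination of them is governed by a field of degree $e^{O(j)}$. This is why the Riemann hypothesis suffices even when $j$ is a power of $\log X$.

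\section{Background}\label{background}

A prime $P$ is a monic irreducible polynomial or a positive prime number. We write $|d|$ for the norm of $d$ and $\omega(d)$ for its number of prime factors. Throughout, $\ell=\log X$ and $X$ is large. The letter $C$ denotes a constant depending on $K,\Sigma,V$, whose value may vary.

Let $S\supset\Sigma$ be finite. All cochains are continuous. The group $H^1(G_S,M)$ is finite for a finite $2$-primary module $M$. For a stable lattice $T$ in a $2$-adic representation $V$, the $\Z_2$-module $H^1(G_S,T)$ is finitely generated and $H^1(G_S,T)\otimes\Q_2=H^1(G_S,V)$; see \cite[Chapter VIII]{nsw} and \cite{tate}. If $2M=0$, we put $M^*=\Hom(M,\F_2)$. We identify $\F_2$ with $\mu_2$, and write $\inv_v\colon H^2(K_v,\F_2)\to\F_2$ for the local invariant, which is injective.

\begin{lem}\label{cft}
\begin{enumerate}
\item The local invariants of a class in $H^2(K,\F_2)$ sum to zero.
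\item A class in $H^2(G_S,\F_2)$ which vanishes at every $v\in S$ is zero.
\item Let $M$ be a finite $\F_2[G_S]$-module, and choose subgroups $\mathcal{L}_v\subset H^1(K_v,M)$ for $v\in S$. Let $W\subset H^1(G_S,M)$ and $W^*\subset H^1(G_S,M^*)$ be cut out by the conditions $\mathcal{L}_v$ and $\mathcal{L}_v^\perp$ respectively. Then
$$\frac{|W|}{|W^*|}=\frac{|H^0(G_S,M)|}{|H^0(G_S,M^*)|}\prod_{v\in S}\frac{|\mathcal{L}_v|}{|H^0(K_v,M)|}.$$
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the reciprocity law for the Brauer group, and part (3) is the Greenberg--Wiles formula \cite[Theorem 8.7.9]{nsw}. By Poitou--Tate duality, the group of classes in (2) is dual to the group of quadratic characters which are unramified outside $S$ and trivial at each place of $S$. Neither $\Q$ nor $\F_q(x)$ has an unramified quadratic extension in which $\infty$ splits.
\end{proof}

We partition the primes into \emph{cells}. For $K=\F_q(x)$, the cell of height $y=q^\nu$ consists of the primes of degree $\nu$. For $K=\Q$, the cell of height $y=(1+1/\ell)^\nu$ consists of the primes in $[y,(1+1/\ell)y)$. A cell of height $\ell^{10}\le y\le X^2$ contains $\gg y/\ell^2$ primes.

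\begin{lem}\label{cheb}
Fix a finite Galois extension $K_1/K$, and let $S=\Sigma(d_0)$ with $|d_0|\le X^2$. Let $F/K$ be Galois with group $H$ and unramified outside $S$, with $F\supset K_1$ and $[F:K_1]$ a power of $2$. Suppose that $f\colon H\to[-1,1]$ and that some $\gamma\in[H,H]$ satisfies $f(\sigma\gamma)=-f(\sigma)$ for all $\sigma$. Let $f[P]$ be the mean of $f$ over the Frobenius class of $P$. Then, assuming GRH if $K=\Q$, every cell $\mathcal{C}$ of height $y\le X^2$ satisfies
$$\sum_{P\in\mathcal{C}\setminus S}f[P]\ll |H|^2\,\ell\sqrt y.$$
\end{lem}
\begin{proof}
Let $\mathfrak{c}$ be a conjugacy class in $H$. If $K=\Q$, then by \cite[Th\'eor\`eme 4]{serre} the number of unramified primes up to $y$ with Frobenius class $\mathfrak{c}$ is
$$\frac{|\mathfrak{c}|}{|H|}\Big(\operatorname{Li}(y)+O\big(\sqrt y\,(\log|\disc F|+|H|\log y)\big)\Big).$$
Also $\log|\disc F|\ll|H|(\ell+\log|H|)$ by \cite[Proposition 6]{serre}.

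If $K=\F_q(x)$, let $\F_{q^e}$ be the constant field of $F$ and $g_F$ its genus. A prime of degree $\nu$ can have class $\mathfrak{c}$ only if $\mathfrak{c}$ acts on $\F_{q^e}$ as the $\nu^{\text{th}}$ power of Frobenius. In that case, by \cite{ms}, the number of such primes is
$$\frac{e|\mathfrak{c}|}{|H|}\frac{q^\nu}{\nu}+O\big(|\mathfrak{c}|(g_F+\ell)q^{\nu/2}\big).$$
As $F/K_1$ is tame, the Riemann--Hurwitz formula gives $g_F\ll|H|\ell$.

In both cases the main terms cancel, because $f$ sums to zero on each coset of $[H,H]$.
\end{proof}

Finally, we recall that $\omega(d)\ll\ell/\log\ell$ for $d\in\mathcal{D}(X)$. For an integer $N\ge\ell^{1/4}$ we have
\begin{equation}\label{manyprimes}
\#\{d\in\mathcal{D}(X):\omega(d)\ge N\}\ll\frac{X}{N!}\Big(\sum_{|P|\le X}\frac1{|P|}\Big)^N\le X\Big(\frac{C\log\ell}{N}\Big)^N\le X\ell^{-N/5}.
\end{equation}

\section{Setup of the proof and initial lemmas}\label{setup}

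We begin with two reductions. The part of $d$ composed of primes in $\Sigma$ has finitely many possible values, and its character can be absorbed into $V$. So we may assume that $d$ has no prime factor in $\Sigma$. Also, $h(d)$ is at most the sum of the corresponding dimensions for the composition factors of $V$, and $\Phi(R/n,\ell)\ge\Phi(R,\ell)/n^2$ for $n\ge1$. So we may assume that $V$ is irreducible. Let $n=\dim V$.

Up to scaling, $V$ has finitely many stable lattices. Indeed, fix one lattice $T_0$ among them. Each vector in the compact set $T_0\setminus2T_0$ generates an open submodule, so there is $e$ such that all these submodules contain $2^eT_0$. Every stable lattice thus has a multiple lying between $2^eT_0$ and $T_0$. Let $\mathcal{T}$ be a finite set of representatives.

For $T\in\mathcal{T}$, put $T_d=T\otimes\chi_d$ and $M=T/2T$. Note that $T_d/2T_d=M$ for every $d$.

\begin{lem}\label{local}
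Let $P\mid d$. The image $\mathcal{L}_P$ of $H^1(K_P,T_d)$ in $H^1(K_P,M)$ has order $|H^0(K_P,M)|$, and it contains no nonzero unramified class.
\end{lem}
\begin{proof}
The inertia group $I$ at $P$ is an extension of $\Z_2$ by a group of odd pro-order, and a generator of $\Z_2$ acts on $T_d$ by $-1$. Hence $T_d^I=0$, so that $H^1(K_P,T_d)$ injects into $H^1(I,T_d)$. Evaluation at the generator identifies both $H^1(I,T_d)$ and $H^1(I,M)$ with $M$. It follows that the composite
$$H^1(K_P,T_d)\to H^1(K_P,M)\to H^1(I,M)$$
is injective. This proves the second claim, and shows that $H^1(K_P,T_d)$ is killed by $2$. The sequence $0\to T_d\xrightarrow{2}T_d\to M\to0$ now gives $H^0(K_P,M)\cong H^1(K_P,T_d)\cong\mathcal{L}_P$.
\end{proof}

Restricting to inertia at each prime dividing $d$, we also see that
\begin{equation}\label{trivial}
2^{h(d)}\le|H^1(G_{\Sigma(d)},M)|\le C\,2^{n\omega(d)}.
\end{equation}

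For the rest of this section we fix a square-free $d_0$ with $|d_0|\le X^2$, put $S=\Sigma(d_0)$, and consider square-free $d=d_0d_1$. We regard $H^1(G_S,M)$ as the subspace of $H^1(G_{\Sigma(d)},M)$ consisting of the classes unramified at the primes dividing $d_1$. Define
$$Y_T(d)=H^1(G_S,M)\cap\operatorname{im}\big(H^1(G_{\Sigma(d)},T_d)\to H^1(G_{\Sigma(d)},M)\big).$$

Let $\Gamma\subset G_S$ be the subgroup which acts trivially on $M$, and also on $\overline{\F}_q$ if $K=\F_q(x)$. The quotient $G_S/\Gamma$ is topologically finitely generated and independent of $d_0$. So if $E$ is $M^*$ or a subquotient of $M$, then
\begin{equation}\label{restriction}
\big|\ker\big(H^1(G_S,E)\to\Hom(\Gamma,E)\big)\big|=|H^1(G_S/\Gamma,E)|\le C.
\end{equation}
A tuple $a=(a_1,\dots,a_j)\in H^1(G_S,M)^j$ restricts to a homomorphism $\Gamma\to M^j$, whose image is a $G_S$-submodule. We call $a$ \emph{full} if this homomorphism is surjective.

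\begin{lem}\label{full}
Let $R$ be sufficiently large. Suppose that $h(d)\ge R$, that $\omega(d_1)\le R/(16n^2)$, and that $1\le j\le R/(8n^3)$. Then for some $T\in\mathcal{T}$, the set $Y_T(d)^j$ contains at least $\frac12\cdot2^{jR/(2n)}$ full tuples.
\end{lem}
\begin{proof}
Write $h=h(d)$. For a stable lattice $T$, let $\Lambda(T)$ be the image of $H^1(G_{\Sigma(d)},T_d)$ in $H^1(G_{\Sigma(d)},V\otimes\chi_d)$. This is a lattice of rank $h$. With respect to fixed Haar measures, the ratio $\vol\Lambda(T)/(\vol T)^{h/n}$ is unchanged when $T$ is scaled. Choose $T\in\mathcal{T}$ for which it is largest, and write $Y=Y_T(d)$.

Let $\pi\colon M\to E$ be a surjection onto a simple module, and let $T'$ be the kernel of $T\to E$. By the choice of $T$,
$$[\Lambda(T):\Lambda(T')]\ge[T:T']^{h/n}\ge2^{R/n}.$$
The image of $H^1(G_{\Sigma(d)},T_d)$ in $H^1(G_{\Sigma(d)},E)$ is isomorphic to the cokernel of the map $H^1(G_{\Sigma(d)},T'_d)\to H^1(G_{\Sigma(d)},T_d)$, so it has at least $2^{R/n}$ elements. Requiring the reduction modulo $2$ to be unramified at the primes dividing $d_1$ defines a subgroup of index at most $2^{n\omega(d_1)}\le2^{R/(16n)}$. Together with \eqref{restriction}, this shows that the linear map
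$$Y\to\Hom(\Gamma,E),\qquad y\mapsto\pi\circ y|_\Gamma,$$
has an image of size at least $2^{R/(2n)}$. In particular, $|Y|\ge2^{R/(2n)}$.

If $a\in Y^j$ is not full, then there are a composition factor $E$ of $M$ and equivariant maps $\pi_1,\dots,\pi_j\colon M\to E$, not all zero, such that $\sum_i\pi_i\circ a_i$ vanishes on $\Gamma$. There are at most $n2^{n^2j}$ choices of these data. By the previous paragraph, each choice accounts for a proportion at most $2^{-R/(2n)}$ of $Y^j$. Since $n2^{n^2j-R/(2n)}\le1/2$, the lemma follows.
\end{proof}

Let $\mathcal{X}=\Hom(G_S,\{\pm1\})$, so that $|\mathcal{X}|\le C2^{\omega(d_0)}$. For a product $d_1=P_1\cdots P_w$ of primes outside $S$, define its \emph{signature} to be the character
$$s(d_1)\colon\mathcal{X}\to\{\pm1\},\qquad\chi\mapsto\prod_{\nu\le w}\chi(\mathrm{Frob}_{P_\nu}).$$
By quadratic reciprocity, the signature determines the residue symbols of $d_1$ at the primes of odd norm in $S$. It also determines $d_1\bmod8$ if $K=\Q$, and the parity of $\deg d_1$ if $K=\F_q(x)$. It therefore determines the square class of $d_1$ in $K_v$ for every $v\in S$.

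In particular, for $P\mid d_0$ the group $\mathcal{L}_P$ of Lemma \ref{local} depends only on $T$ and $s=s(d_1)$. For $v\in\Sigma$ put $\mathcal{L}_v=H^1(K_v,M)$. Let $W=W_{T,s}$ and $W^*=W^*_{T,s}$ be the resulting groups in Lemma \ref{cft}(3). The elements of $W^*$ are trivial at every $v\in\Sigma$. By Lemmas \ref{cft}(3) and \ref{local}, and by \eqref{trivial},
\begin{equation}\label{sizes}
Y_T(d)\subset W,\qquad|W|\le C|W^*|,\qquad|W|\le C\,2^{n\omega(d_0)}.
\end{equation}
If cocycles $a,b$ on $G_S$ represent elements of $W,W^*$, then $a\cup b$ is trivial at each $v\in S$. By Lemma \ref{cft}(2), there is a cochain $\theta\colon G_S\to\F_2$ with $\partial\theta=a\cup b$, that is,
\begin{equation}\label{theta}
\theta(\sigma\tau)=\theta(\sigma)+\theta(\tau)+\langle a(\sigma),\sigma b(\tau)\rangle.
\end{equation}

\begin{lem}\label{reciprocity}
Let $d=d_0d_1$ and $d'=d_0d_1'$ with $s(d_1)=s(d_1')=s$. Let $a$ be a cocycle on $G_S$ whose class lies in $Y_T(d)\cap Y_T(d')$. For each $P\mid d_1d_1'$, choose any Frobenius element $\phi_P\in G_S$. Then there are $u_P,u_P'\in M$ such that
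$$\sum_{P\mid d_1}\Big(\theta(\phi_P)+\langle u_P,b(\phi_P)\rangle\Big)=\sum_{P\mid d_1'}\Big(\theta(\phi_P)+\langle u'_P,b(\phi_P)\rangle\Big)$$
for every cocycle $b$ with class in $W^*$ and every $\theta$ satisfying \eqref{theta}. The elements $u_P,u_P'$ do not depend on $b$ or $\theta$.
\end{lem}
\begin{proof}
Choose cocycles $\alpha\colon G_{\Sigma(d)}\to T_d$ and $\alpha'\colon G_{\Sigma(d')}\to T_{d'}$ lifting the class of $a$. After adding coboundaries, both reduce to $a$ itself. We view them as functions from the absolute Galois group to $T$, and put $z=(\alpha'-\alpha)/2$. Write $\chi_{d'}=(1-2\eta)\chi_d$, where $\eta$ takes values in $\{0,1\}$. Subtracting the two cocycle relations gives
\begin{equation}\label{zrel}
z(\sigma\tau)=z(\sigma)+\chi_d(\sigma)\,\sigma z(\tau)-\eta(\sigma)\chi_d(\sigma)\,\sigma\alpha'(\tau).
\end{equation}
Let $\bar z$ be the reduction of $z$ modulo $2$, and view $\eta$ as a character with values in $\F_2$. Then $\partial\bar z=\eta\cup a$. It follows that
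$$\psi=\bar z\cup b+\eta\cup\theta$$
is a $2$-cocycle with values in $\F_2$. We compute its local invariants.

Let $v\in S$. Since the signatures agree, $\eta$ vanishes on the decomposition group at $v$. There we have $\psi=\bar z\cup b$, and by \eqref{zrel} the function $z$ is a cocycle with values in $T_d$. So the class of $\bar z$ lies in $\mathcal{L}_v$. The class of $b$ lies in $\mathcal{L}_v^\perp$, and hence $\inv_v\psi=0$.

If $v\notin S$ and $v\nmid d_1d_1'$, then all the cochains factor through the unramified quotient $\widehat\Z$ of the decomposition group. As $H^2(\widehat\Z,\F_2)=0$, we again have $\inv_v\psi=0$.

Finally let $P\mid d_1d_1'$, and work on a decomposition group which gives rise to $\phi_P$. The class of $a$ is unramified at $P$, so it is locally trivial by Lemma \ref{local}, applied to $d$ or to $d'$. Write $a=\partial\mu$ on this group, with $\mu\in M$. Then
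$$\psi=(\bar z+\eta\cup\mu)\cup b+\eta\cup(\theta+\mu\cup b),$$
and both expressions in parentheses are cocycles. The first of them does not involve $b$ or $\theta$. An unramified cocycle is determined by its value at Frobenius, so the invariant of the first term is $\langle u,b(\phi_P)\rangle$, for some $u\in M$ independent of $b$ and $\theta$.

In the second term, $\theta+\mu\cup b$ is an unramified character. The invariant of this term is therefore $\theta(\phi_P)+\langle\mu,b(\phi_P)\rangle$ if $\eta$ is ramified at $P$, and zero otherwise. Now $\eta$ is ramified at $P$ precisely when $P$ divides just one of $d_1,d_1'$. If $P$ divides both, then $\theta(\phi_P)$ appears on both sides of the claimed identity. The lemma thus follows from Lemma \ref{cft}(1).
\end{proof}

We can now prove the key estimate. Let $\mathcal{C}_1,\dots,\mathcal{C}_w$ be cells, not necessarily distinct, with $w\le\ell$ and heights $y_1,\dots,y_w\le X^2$. Choose $P_\nu\in\mathcal{C}_\nu\setminus S$ uniformly and independently, and put $d_1=P_1\cdots P_w$.

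\begin{lem}\label{key}
There is a constant $C_0$ with the following property. Suppose that
\begin{equation}\label{large}
\log y_\nu\ge C_0(j+\log\ell)\qquad\text{for all }\nu\le w.
\end{equation}
Let $T\in\mathcal{T}$, let $s$ be a signature, and let $a\in W_{T,s}^j$ be full. Let $\mathcal{A}$ be the event that $d_1$ is square-free, $s(d_1)=s$, and $a\in Y_T(d_0d_1)^j$. Then
$$\Prob(\mathcal{A})\le2^{2njw}\Big(\frac{C^{j^2}\,\Prob(s(d_1)=s)}{|W^*|^j}+(y_1\cdots y_w)^{-1/4}\Big).$$
\end{lem}
\begin{proof}
Fix cocycles $a_1,\dots,a_j$ representing $a$, and cocycles $b_1,\dots,b_\rho$ representing a basis of $W^*$. Choose $\theta_{ik}$ with $\partial\theta_{ik}=a_i\cup b_k$. For $\sigma\in G_S$ and $u\in M^j$, put
$$\mathbf{v}(\sigma,u)=\big(\theta_{ik}(\sigma)+\langle u_i,b_k(\sigma)\rangle\big)_{i\le j,\,k\le\rho}\in\F_2^{j\rho}.$$
We may assume that $\mathcal{A}$ occurs for some value $d_1'$ of $d_1$. Fix Frobenius elements $\phi_P$ for $P\mid d_1'$, and let $\Omega$ be the set of all sums $\sum_{P\mid d_1'}\mathbf{v}(\phi_P,u_P')$ with $u'_P\in M^j$. Then $|\Omega|\le2^{njw}$.

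We enlarge the probability space as follows. Let $\sigma_\nu=\phi_{P_\nu}$ if $P_\nu\mid d_1'$, and otherwise let $\sigma_\nu$ be a Haar-random conjugate of a Frobenius element at $P_\nu$. Let $u^{(\nu)}$ be uniform in $M^j$. All these choices are made independently. Put
$$Z=\sum_{\nu\le w}\mathbf{v}(\sigma_\nu,u^{(\nu)}).$$
Suppose that $\mathcal{A}$ occurs. Applying Lemma \ref{reciprocity} to each $a_i$, we see that, whatever the $\sigma_\nu$ are, at least one of the $2^{njw}$ values of $(u^{(\nu)})_\nu$ gives $Z\in\Omega$. By Fourier inversion,
\begin{equation}\label{fourier}
\Prob(\mathcal{A})\le2^{njw}\,\Prob\big(s(d_1)=s,\ Z\in\Omega\big)\le\frac{2^{2njw}}{|W^*|^j}\sum_{\xi\in\F_2^{j\rho}}\Big|\mathbb{E}\big[\mathbf{1}_{s(d_1)=s}(-1)^{\xi\cdot Z}\big]\Big|.
\end{equation}
For each $\xi$, put
$$b^\xi=\Big(\sum_k\xi_{ik}b_k\Big)_{i\le j},\qquad\theta^\xi=\sum_{i,k}\xi_{ik}\theta_{ik}.$$
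Then $a,b^\xi,\theta^\xi$ satisfy \eqref{theta} for the natural pairing of $M^j$ with $(M^*)^j$. Call $\xi$ \emph{degenerate} if $b^\xi$ vanishes on the kernel of $a|_\Gamma$.

If $\xi$ is degenerate, then $b^\xi|_\Gamma$ is the composite of $a|_\Gamma$ with one of the $2^{n^2j^2}$ linear maps $M^j\to(M^*)^j$. By \eqref{restriction}, each such map arises from at most $C^j$ values of $\xi$. So at most $C^{j^2}$ values of $\xi$ are degenerate. For each of these we bound the expectation in \eqref{fourier} by $\Prob(s(d_1)=s)$, which gives the first term in the lemma.

Now suppose that $\xi$ is not degenerate. The indicator $\mathbf{1}_{s(d_1)=s}$ is the mean over $\chi\in\mathcal{X}$ of $s(\chi)\prod_\nu\chi(\sigma_\nu)$. Averaging over the $u^{(\nu)}$ and using independence, we get
\begin{equation}\label{factor}
\Big|\mathbb{E}\big[\mathbf{1}_{s(d_1)=s}(-1)^{\xi\cdot Z}\big]\Big|\le\max_{\chi\in\mathcal{X}}\prod_{\nu\le w}\big|\mathbb{E}f_\chi(\sigma_\nu)\big|,\qquad f_\chi(\sigma)=\chi(\sigma)(-1)^{\theta^\xi(\sigma)}\mathbf{1}_{b^\xi(\sigma)=0}.
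\end{equation}
By \eqref{theta}, the formula
$$\sigma\cdot(x_1,x_2,x_3)=\big(x_1+\langle a(\sigma),\sigma x_2\rangle+x_3\theta^\xi(\sigma),\ \sigma x_2+x_3b^\xi(\sigma),\ x_3\big)$$
defines a representation of $G_S$ on $\F_2\oplus(M^*)^j\oplus\F_2$. Let $F$ be the field cut out by this representation together with $\chi$, and let $H$ be its Galois group. Then $f_\chi$ factors through $H$, the field $F$ is a $2$-extension of the field cut out by $M$, and $|H|\le C2^{2nj}$. Note that this bound is independent of $\rho$.

Since $\xi$ is not degenerate, there is $\tau\in\Gamma$ with $a(\tau)=0$ and $b^\xi(\tau)\ne0$. Since $a$ is full, there is $\tau'\in\Gamma$ with $\langle a(\tau'),b^\xi(\tau)\rangle=1$. Define a commutator $\gamma$ by $\tau'\tau=\tau\tau'\gamma$. We have $b^\xi(\gamma)=0$ and $\chi(\gamma)=1$, and \eqref{theta} gives
$$\theta^\xi(\gamma)=\theta^\xi(\tau'\tau)+\theta^\xi(\tau\tau')=\langle a(\tau'),b^\xi(\tau)\rangle+\langle a(\tau),b^\xi(\tau')\rangle=1.$$
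Consequently $b^\xi(\sigma\gamma)=b^\xi(\sigma)$ and $\theta^\xi(\sigma\gamma)=\theta^\xi(\sigma)+1$ for all $\sigma\in G_S$. Thus $f_\chi(\sigma\gamma)=-f_\chi(\sigma)$, and Lemma \ref{cheb} applies. The $O(\ell)$ primes dividing $d_1'$ can be estimated trivially, and we obtain
$$\big|\mathbb{E}f_\chi(\sigma_\nu)\big|\le C\,2^{4nj}\ell^3y_\nu^{-1/2}\le y_\nu^{-1/4}$$
if $C_0$ is large enough. Inserting this into \eqref{factor} and \eqref{fourier} gives the second term.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{proof_main}

We will choose small constants $\kappa,\delta>0$ depending on $K,\Sigma,V$. The theorem is trivial for bounded $R$, and by \eqref{trivial} it is trivial for bounded $X$. So we may assume that $R$ and $X$ are large in terms of $\kappa$ and $\delta$.

\subsection{The range $R\le\delta\ell/\log\ell$}
We choose the parameters
\begin{equation}\label{parameters}
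U=\Big(\frac{\ell}{R\log\ell}\Big)^{1/3},\qquad N=\lceil RU\rceil,\qquad j=\big\lfloor\kappa\min\{R,U\log\ell\}\big\rfloor.
\end{equation}
Then $U\ge\delta^{-1/3}$ and $\ell^{1/4}\le N\le2RU$, and
\begin{equation}\label{phi}
\Phi(R,\ell)=R\min\{R,U\log\ell\}\le\ell.
\end{equation}

The \emph{type} of $d$ records how many prime factors it has in each cell. Consider the types of the elements of $\mathcal{D}(X)$. Two square-free elements of one such type have norms within a factor $(1+1/\ell)^{2\ell}\le e^2$ of each other. Hence these types together contain $O(X)$ elements. By \eqref{manyprimes} and \eqref{phi}, we may discard the $d\in\mathcal{D}(X)$ with $\omega(d)\ge N$ or $|d|\le\sqrt X$. It is then enough to fix the type of a remaining $d$, and to prove that a uniformly random square-free $d$ of this type, with no prime factor in $\Sigma$, satisfies
\begin{equation}\label{goal}
\Prob(h(d)\ge R)\ll2^{-jR/(4n)}.
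\end{equation}
Indeed, $jR\ge\kappa\Phi(R,\ell)/2$.

Let $y_1\ge y_2\ge\cdots$ be the heights of the cells $\mathcal{C}_1,\mathcal{C}_2,\dots$ of the prime factors of $d$, listed with multiplicity. There are fewer than $N$ of them, and $\sum\log y_\nu\ge\ell/3$. Suppose that exactly $N'$ of them satisfy $\log y_\nu\ge\ell/(6N)$. Then $\sum_{\nu\le N'}\log y_\nu\ge\ell/6$. Put
$$w=\min\Big\{N',\Big\lfloor\frac{R}{16n^2}\Big\rfloor\Big\}.$$
We have $w/N'\ge1/(64n^2U)$. Since $\ell=RU^3\log\ell$ and the heights are non-increasing, it follows that
\begin{equation}\label{heights}
\log y_w\ge\frac{U^2\log\ell}{12},\qquad\log(y_1\cdots y_w)\ge\frac{RU^2\log\ell}{384n^2}.
\end{equation}
As $j\le U\log\ell$, the first inequality implies \eqref{large} when $\delta$ is small enough.

Given $d$, choose distinct prime factors $P_\nu\in\mathcal{C}_\nu$ for $\nu\le w$, uniformly among all such choices. Put $d_1=P_1\cdots P_w$ and $d_0=d/d_1$, and condition on $d_0$. Then $(P_1,\dots,P_w)$ has the distribution used in Lemma \ref{key}, conditioned on the $P_\nu$ being distinct. Each set $\mathcal{C}_\nu\setminus S$ has more than $2w$ elements, so this last conditioning multiplies probabilities by at most $2^w$.

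Let $\mathcal{N}$ be the number of pairs $(T,a)$ with $T\in\mathcal{T}$ and $a$ a full tuple in $Y_T(d)^j$. We sum Lemma \ref{key} over $T$, $s$ and $a\in W_{T,s}^j$, and get
$$\mathbb{E}[\mathcal{N}\mid d_0]\le2^{3njw}\sum_{T\in\mathcal{T}}\sum_s\bigg(C^{j^2}\Big(\frac{|W_{T,s}|}{|W^*_{T,s}|}\Big)^j\Prob(s(d_1)=s)+\frac{|W_{T,s}|^j}{(y_1\cdots y_w)^{1/4}}\bigg).$$
Here the probabilities are those of Lemma \ref{key}, and they sum to $1$. By \eqref{sizes}, the first terms therefore contribute at most $C^{j^2}$ to the double sum. There are at most $C2^N$ signatures, so by \eqref{sizes}, \eqref{parameters} and \eqref{heights} the second terms contribute at most
$$\frac{\exp(CjN)}{(y_1\cdots y_w)^{1/4}}\le\exp\Big(\Big(2C\kappa-\frac1{1536n^2}\Big)RU^2\log\ell\Big)\le1,$$
provided that $\kappa$ is small enough. Since $w\le R/(16n^2)$ and $j\le\kappa R$, after decreasing $\kappa$ if necessary we have
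$$\mathbb{E}[\mathcal{N}]\le2^{3jR/(16n)}C^{j^2}\le2^{jR/(4n)}.$$
We may also assume that $\kappa\le1/(8n^3)$. By Lemma \ref{full}, the inequality $h(d)\ge R$ then forces $\mathcal{N}\ge\frac12\cdot2^{jR/(2n)}$. Markov's inequality gives \eqref{goal}.

\subsection{The range $R>\delta\ell/\log\ell$}
By \eqref{trivial}, no $d\in\mathcal{D}(X)$ has $h(d)\ge R$ unless $R\le C\ell/\log\ell$. In that case, with $R_1=\delta\ell/\log\ell$, we have $\Phi(R,\ell)\ll\ell\ll\Phi(R_1,\ell)$. The bound already proved for $R_1$ implies the bound for $R$, with a smaller value of $c$. This completes the proof of Theorem \ref{thm_main}. \qed

\section{Zeros and ranks}\label{applications}

\begin{proof}[Proof of Theorem \ref{thm_zeros}]
Put $\lambda=q^{1/2+it}$. For $D\in\Hg$, let $C_D$ be the smooth projective curve $y^2=D(x)$ and let $J_D$ be its Jacobian. By Weil's theorems, Frobenius acts semisimply on $T_2J_D\otimes\Q_2$, and $r_t(D)$ is the multiplicity of $\lambda$ as a root of its characteristic polynomial.

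We may assume that $r_t(D)>0$ for some $D$. Then $\lambda$ and $q/\lambda$ are algebraic integers, so $\lambda$ is a unit under a fixed embedding $\overline{\Q}\subset\overline{\Q}_2$. Take $\Sigma=\{\infty\}$ and $V=\Q_2(\lambda)$. We let $G_\Sigma$ act on $V$ through $\operatorname{Gal}(\overline{\F}_q/\F_q)$, with arithmetic Frobenius acting by $\lambda$.

Since $\lambda\ne1$, the group $\operatorname{Gal}(\overline{\F}_q/\F_q)$ has no cohomology with coefficients in $V$. By inflation and restriction,
$$H^1(\pi_1(C_D),V)\cong\Hom_{\operatorname{Gal}(\overline{\F}_q/\F_q)}(T_2J_D,V).$$
This space has dimension $r_t(D)$ over $\Q_2(\lambda)$, and the hyperelliptic involution acts on it by $-1$. It injects into $H^1(G',V)$, where $G'$ is the kernel of $\chi_D$ on $G_{\Sigma(D)}$. The $(-1)$-eigenspace of $H^1(G',V)$ is $H^1(G_{\Sigma(D)},V\otimes\chi_D)$. Hence $r_t(D)\le h(D)$, and the main bound follows from Theorem \ref{thm_main} with $X=q^{2g+1}$.

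We have $\Phi(R,g)\gg R^2$ for $R\le g^{1/4}$. For $R\le c_Bg/\log g$ we have
$$\Phi(R,g)\ge R\min\{R,\ c_B^{-1/3}\log g\}.$$
Taking $c_B$ small enough gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_moments}]
Take $B=2k+1$, and let $\mathcal{E}$ be the set of $D\in\Hg$ with $r_0(D)>c_Bg/\log g$. Since $\Phi(c_Bg/\log g,g)\gg g$, Theorem \ref{thm_zeros} gives $|\mathcal{E}|\ll q^{(2-\delta)g}$. It also gives
$$\frac1{|\Hg|}\sum_{D\in\Hg\setminus\mathcal{E}}(1+r_0(D))^{2kr_0(D)}\ll1+\sum_{R\ge1}(1+R)^{2kR}R^{-BR}\ll1.$$
By \cite[Corollary 1.2]{shen}, the proportion of $D\in\Hg$ with $r_0(D)\ge1$ is $O(g^{-1/2000})$. As $g\beta\ge1$, the Cauchy--Schwarz inequality shows that these $D$ contribute $O(g^{-1/4000})$ to the average in the corollary. Every other term of the sum equals $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_ranks}]
Let $\Sigma$ contain the places of bad reduction of $A$, and let $V=T_2A\otimes\Q_2$. The Kummer map embeds $A^d(K)\otimes\Q_2$ in $H^1(G_{\Sigma(d)},V\otimes\chi_d)$. So $\rank A^d(K)\le h(d)$, which proves the first claim.

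As in \eqref{trivial}, we have $h(d)\le C\ell/\log\ell$ on $\mathcal{D}(X)$. For $R$ up to this size, $\Phi(R,\ell)\gg\min\{R^2,R\log\ell\}$. Hence, for some $c'>0$, the left side of \eqref{expmom} is
$$\ll X\sum_{R\ge0}\Big(e^{mR-c'R^2}+e^{mR-c'R\log\ell}\Big).$$
The first terms sum to $O(\exp(m^2/(4c')))$, and the second terms sum to $O(1)$ when $m\le\frac{c'}{2}\log\ell$.
\end{proof}

\end{document}
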